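# Subalgebras of abelian von Neumann algebras: reflexivity of subnormal tuples

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $d$-tuple of operators is subnormal if it is the restriction of commuting normal operators to a common invariant subspace. We show that every subnormal tuple is reflexive. We also show that every weak\* continuous functional $L$ on the algebra it generates has the form $L(A)=\langle Af,h\rangle$, with $\|f\|\|h\|$ as close as we like to $\|L\|$. For $d=1$ these are theorems of Olin and Thomson and of Bercovici and Conway. For $d\ge2$ they were known under additional hypotheses. We assume nothing about the spectrum, the multiplicity or the number of operators.

**Contents**

Introduction

*Part I: Function theory*

1. Densities and the compression map
2. Domination by a single vector
3. Moving a given vector

*Part II: Operator theory*

4. The cyclic case
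5. Factorization and reflexivity
6. Applications

Appendix: A variational principle

References

## Introduction

A family $\mathcal G$ of operators on a Hilbert space $H$ is *subnormal* if its members extend to mutually commuting normal operators on a larger Hilbert space. Let $\mathcal W(\mathcal G)$ be the weak\* closed unital algebra generated by $\mathcal G$. We ask whether this algebra can be recovered from the invariant subspaces of $\mathcal G$.

A linear space $\mathcal S\subseteq\mathcal B(H)$ is *reflexive* if it contains every operator $T$ satisfying
$$Tf\in\overline{\mathcal Sf},\qquad f\in H .$$
For a unital algebra, this condition says that $T$ leaves every invariant subspace of $\mathcal S$ invariant. We prove the following.

**Theorem.** *Let $\mathcal G$ be any subnormal family of operators on $H$.*

1. *For every weak\* continuous linear functional $L$ on $\mathcal W(\mathcal G)$ and every $\epsilon>0$ there are $f,h\in H$ such that*
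$$L(A)=\langle Af,h\rangle\quad (A\in\mathcal W(\mathcal G)),\qquad \|f\|\,\|h\|\le\|L\|+\epsilon .$$
2. *$\mathcal W(\mathcal G)$ is reflexive, and so is each of its weak\* closed linear subspaces.*

In the language of dual algebras, (1) is property $(\mathbb A_1(1))$.

Sarason [19] proved reflexivity for commuting normal operators and for analytic Toeplitz operators. Brown [9] found invariant subspaces for a single subnormal operator by factoring functionals. Olin and Thomson [18] developed his method and proved that a single subnormal operator is reflexive. The sharp factorization for one operator is due to Bercovici and Conway [6].

In several variables, Yan [21] proved that invariant subspaces exist. Reflexivity was established for commuting isometries by Bercovici [5], for jointly quasinormal families by Azoff and Ptak [4], and for spherical isometries by Didas [11], with an extension by Eschmeier [14]. Eschmeier [13] and Didas and Eschmeier [12] treated subnormal tuples with rich spectrum in the ball and in certain other domains. These results rely on algebraic relations among the operators or on the function theory of a particular domain. To our knowledge, the reflexivity of an arbitrary subnormal tuple has remained open, even for pairs.

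Our argument has parallels with Arveson's treatment of $d$-contractions [2], in which one Hilbert norm on the polynomials controls a whole class of tuples. We note three of these parallels.

- A tuple is studied through a completely positive map that is multiplicative on one side, an $\mathcal A$-morphism [2, §6].
- The model is built by capturing part of the data and feeding the remainder back into the same positive map [2, Theorem 4.5].
- One passes from an algebra $\mathcal A$ to the self-adjoint algebra it generates through the span of $\mathcal A\mathcal A^*$ [2, (5.8)].

The $d$-shift is not subnormal when $d\ge2$, and the resemblance is to this scheme rather than the theorems of [2]. Our positive map is the compression of an abelian von Neumann algebra to $H$. The part of a functional that a vector $f$ fails to dominate can be fed back through this map, and is then dominated by finitely many vectors of $H$ with no increase in mass. A small random combination of those vectors is added to $f$. In section 2 we show that this process leaves no defect.

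Several other ingredients have predecessors. Filling the space under a prescribed modulus by small increments is the idea behind Aleksandrov's construction of inner functions [1]. Random choice followed by correction of the error goes back to de Leeuw, Kahane and Katznelson [16]. We replace the infinite iteration by the variational principle of Borwein and Preiss [7]. Cauchy transforms are a standard tool for subnormal operators, as in Thomson's proof of Brown's theorem [20]. The passage from an algebra to its subspaces follows [17] and [15].

# Part I: Function theory

## 1. Densities and the compression map

Inner products are linear in the first variable. Hilbert spaces need not be separable.

**Definition 1.1.** A *subnormal pair* $(\mathcal M,H)$ consists of an abelian von Neumann algebra $\mathcal M$ on a Hilbert space $K$ and a closed subspace $H\subseteq K$, such that $\mathcal MH$ spans a dense subspace of $K$ and $\mathcal M$ is generated as a von Neumann algebra by
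$$\mathcal A=\{a\in\mathcal M: aH\subseteq H\}.$$
We call $\mathcal A$ the *multiplier algebra* of the pair.

The algebra $\mathcal A$ is unital and weak\* closed. Since $\mathcal M$ is commutative, the span of $\mathcal A\mathcal A^*$ is a $*$-algebra, and so
$$\mathcal M=\overline{\operatorname{span}}^{\,w^*}\mathcal A\mathcal A^*.\tag{1.2}$$

Every subnormal family gives such a pair. By Fuglede's theorem the normal extensions generate an abelian von Neumann algebra $\mathcal M$, and we cut $K$ down to the closed span of $\mathcal MH$. The extensions then belong to $\mathcal A$.

Let $\phi(b)=P_Hb|_H$ for $b\in\mathcal M$. This is a normal unital completely positive map, and $\phi(a^*b)=\phi(a^*)\phi(b)$ for $a\in\mathcal A$. Thus it is an $\mathcal A^*$-morphism in the sense of [2]. The following fact is classical; compare [8].

**Proposition 1.3.** *The restriction of $\phi$ to $\mathcal A$ is an isometric isomorphism and a weak\* homeomorphism onto a weak\* closed subalgebra of $\mathcal B(H)$.*

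*Proof.* Let $a\in\mathcal A$ and $r>\|\phi(a)\|$, and let $p$ be the spectral projection of $|a|$ for $[r,\infty)$. For $\xi\in H$ and every $n$,
$$r^n\|p\xi\|\le\|a^n\xi\|\le\|\phi(a)\|^n\|\xi\|,$$
so $p\xi=0$. Since $p$ commutes with $\mathcal M$, it vanishes on $K$. Hence $\|a\|=\|\phi(a)\|$. The map is multiplicative on $\mathcal A$ and weak\* continuous, and the remaining assertions follow from the Krein–Smulian theorem. ∎

For the rest of Part I, $\mathcal M$ is any abelian von Neumann algebra on $K$ and $H$ is any closed subspace of $K$. We identify $\mathcal M$ with $L^\infty(\mu)$ and its predual with $L^1=L^1(\mu)$. For $\xi,\eta\in K$, define the *density* $[\xi,\eta]\in L^1$ by
$$\langle b\xi,\eta\rangle=\int b\,[\xi,\eta]\,d\mu,\qquad b\in\mathcal M,\tag{1.4}$$
and put $|\xi|=[\xi,\xi]^{1/2}$. The bracket is sesquilinear and positive. Hence $|[\xi,\eta]|\le|\xi||\eta|$ and $\int|\xi|^2d\mu=\|\xi\|^2$. When $K=L^2(\mu)$, we have $[\xi,\eta]=\xi\bar\eta$. All inequalities between functions are meant almost everywhere.

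**Definition 1.5.** Let $\mathcal S$ be a weak\* closed linear subspace of $\mathcal M$. We say that $H$ *norms* $\mathcal S$ if $\|\phi(a)\|=\|a\|$ for every $a\in\mathcal S$.

A function $k\in L^1$ defines the functional $a\mapsto\int ak\,d\mu$ on $\mathcal S$, which we also denote by $k$. We write $\|\cdot\|_{\mathcal S}$ for the norm of a functional on $\mathcal S$. The weak\* continuous functionals form the Banach space $\mathcal S_*=L^1/\mathcal S_\perp$, whose dual is $\mathcal S$.

The norming hypothesis enters only through the next lemma.

**Lemma 1.6.** *Suppose that $H$ norms $\mathcal S$. For $L\in\mathcal S_*$ and $\delta>0$ there are $k\in L^1$ and $g_1,\dots,g_m\in H$ such that*
$$\|L-k\|_{\mathcal S}\le\delta,\qquad |k|\le\sum_j|g_j|^2,\qquad \sum_j\|g_j\|^2\le\|L\|_{\mathcal S}.$$

*Proof.* Let $\Omega$ be the set of all $k\in L^1$ such that $|k|\le\sum|g_j|^2$ for some finite family in $H$ with $\sum\|g_j\|^2\le1$. This set is convex and balanced. If $\xi,\eta\in H$ are unit vectors, then $[\xi,\eta]\in\Omega$, because $|[\xi,\eta]|\le\frac12(|\xi|^2+|\eta|^2)$. Therefore
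$$\sup_{k\in\Omega}\Big|\int ak\,d\mu\Big|\ge\|\phi(a)\|=\|a\|,\qquad a\in\mathcal S .$$
By the Hahn–Banach theorem, the image of $\Omega$ is norm dense in the unit ball of $\mathcal S_*$. The assertion follows by scaling. ∎

## 2. Domination by a single vector

We now replace the vectors $g_1,\dots,g_m$ of Lemma 1.6 by one vector and remove the error $\delta$. We need this in two situations, so we allow the constraint on $k$ to take a more general form.

**Definition 2.1.** A *field of discs* is a pair of norm continuous maps $c,R:H\to L^1$ with $R(g)\ge0$. We write
$$\Delta(g)=\{k\in L^1:|k-c(g)|\le R(g)\}.$$
The field is *expanding* if there are a constant $\Lambda$ and a real-bilinear map $q:H\times H\to L^1_{\mathbb R}$ with the following two properties. First, $Q(v)=q(v,v)$ satisfies
$$|Q(v)|\le\Lambda|v|^2,\qquad Q(v)+Q(iv)\ge2|v|^2 .\tag{2.2}$$
Second, for each $g\in H$ there is a constant $B_g$ such that for every $k\in\Delta(g)$ one can find $\eta\in K$ with $\|\eta\|\le B_g$ and
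$$|k-c(g+v)|-R(g+v)\le\operatorname{Re}[v,\eta]-Q(v)\qquad\text{for all }v\in H.\tag{2.3}$$

**Theorem 2.4.** *Suppose that $H$ norms $\mathcal S$, and let $(c,R)$ be an expanding field of discs. Let $L\in\mathcal S_*$ and $\epsilon>\|L-c(0)\|_{\mathcal S}$. Then there are $g\in H$ and $k\in\Delta(g)$ such that $\|g\|^2<\epsilon$ and $k$ represents $L$ on $\mathcal S$.*

The proof rests on an estimate for random sums. It shows that a small random step seldom overshoots, when we average over the size of the step.

**Lemma 2.5.** *Let $Q$ be as in Definition 2.1. Let $\eta\in K$ and $g_1,\dots,g_m\in H$, and let $\zeta_1,\dots,\zeta_m$ be independent and uniformly distributed on $\{1,i,-1,-i\}$. Put*
$$w=\sum|g_j|^2,\qquad \gamma=\sum\zeta_jg_j,\qquad Z_s=\big(s|\gamma||\eta|+\Lambda s^2|\gamma|^2-w\big)_+ .$$
*Then $\mathbb E|\gamma|^2=w$, $\ \mathbb E\,Q(\gamma)\ge w$, and*
$$\int_0^1\mathbb E Z_s\,\frac{ds}{s^3}\le|\eta|^2+\tfrac12\Lambda^2w .$$

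*Proof.* The cross terms in $|\gamma|^2$ and in $Q(\gamma)$ have mean zero. So $\mathbb E|\gamma|^2=w$, and by (2.2),
$$\mathbb E\,Q(\gamma)=\tfrac12\sum_j\big(Q(g_j)+Q(ig_j)\big)\ge w .$$
The variables $\zeta_j\bar\zeta_l$ with $j\ne l$ are orthonormal and have mean zero. Hence
$$\mathbb E|\gamma|^4=w^2+\sum_{j\ne l}|[g_j,g_l]|^2\le2w^2 .$$

Where $w=0$ we have $Z_s=0$. Where $w>0$,
$$Z_s\le\big(s|\gamma||\eta|-\tfrac w2\big)_++\big(\Lambda s^2|\gamma|^2-\tfrac w2\big)_+ .$$
Direct integration gives $\int_0^\infty(s\alpha-\frac w2)_+\,s^{-3}ds=\alpha^2/w$ for $\alpha\ge0$. Also $(\alpha-\frac w2)_+\le\alpha^2/(2w)$. Applying these to the first and second terms respectively,
$$\int_0^1Z_s\,\frac{ds}{s^3}\le\frac{|\gamma|^2|\eta|^2}{w}+\frac{\Lambda^2|\gamma|^4}{4w}.$$
Now take expectations. ∎

*Proof of Theorem 2.4.* Define the *defect* of a vector $g\in H$ by
$$D(g)=\inf\{\|L-k\|_{\mathcal S}:k\in\Delta(g)\}.$$
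Given $\ell\in L^1$, move each of its values to the nearest point of the corresponding disc. This gives an element of $\Delta(g)$, and shows that
$$D(g)\le\|L-\ell\|_{\mathcal S}+\int\big(|\ell-c(g)|-R(g)\big)_+d\mu .\tag{2.6}$$
In particular,
$$|D(g)-D(g')|\le\|c(g)-c(g')\|_1+\|R(g)-R(g')\|_1,$$
so $D$ is continuous. Also $D(0)<\epsilon$, because $c(0)\in\Delta(0)$.

Choose $0<\tau<\frac12$ with $D(0)<(1-2\tau)\epsilon$. Apply Lemma A.1 of the Appendix to $\Theta(x)=(1-2\tau)\|x\|^2+D(x)$. We obtain $g\in H$ such that $\|g\|^2<\epsilon$ and
$$\tfrac12\big(D(g+v)+D(g-v)\big)\ge D(g)-(1-\tau)\|v\|^2,\qquad v\in H.\tag{2.7}$$
This vector is fixed from now on. We claim that $D(g)=0$.

Let $\delta>0$. Choose $k\in\Delta(g)$ with $\|L-k\|_{\mathcal S}\le D(g)+\delta$, and let $\eta$ be as in (2.3). Lemma 1.6, applied to the remainder $L-k$, gives $k'\in L^1$ and $g_1,\dots,g_m\in H$. With $w=\sum|g_j|^2$ and $W=\int w\,d\mu$, they satisfy
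$$\|L-k-k'\|_{\mathcal S}\le\delta,\qquad|k'|\le w,\qquad W\le D(g)+\delta .$$
We also have $D(g)\le\|L-k\|_{\mathcal S}\le W+\delta$. Thus $|W-D(g)|\le\delta$.

Let $\gamma$ and $Z_s$ be as in Lemma 2.5. For $0<s\le1$ put
$$Y_s=s\operatorname{Re}[\gamma,\eta]-s^2Q(\gamma).$$
Use (2.6) at the vector $g+s\gamma$ with $\ell=k+k'$, and then (2.3). This gives
$$D(g+s\gamma)\le\delta+\int(w+Y_s)_+\,d\mu .$$
Now
$$(w+Y_s)_+=w+Y_s+(-Y_s-w)_+\le w+Y_s+Z_s ,$$
and $\mathbb EY_s\le-s^2w$. Writing $z(s)=\int\mathbb EZ_s\,d\mu$, we obtain
$$\mathbb E\,D(g+s\gamma)\le\delta+(1-s^2)W+z(s).$$

On the other hand, $\gamma$ and $-\gamma$ have the same distribution, and $\mathbb E\|\gamma\|^2=W$. So (2.7) gives
$$\mathbb E\,D(g+s\gamma)\ge D(g)-(1-\tau)s^2W .$$
Comparing the two estimates, we find
$$\tau s^2W\le2\delta+z(s),\qquad0<s\le1 .$$
Fix $0<r<1$ and integrate against $s^{-3}ds$ over $[r,1]$. By Lemma 2.5,
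$$\tau W\log\frac1r\le\frac{\delta}{r^2}+B_g^2+\tfrac12\Lambda^2W .\tag{2.8}$$
The constants $\tau$, $B_g$ and $\Lambda$ do not depend on $\delta$. Letting $\delta\to0$ gives
$$\tau D(g)\log\frac1r\le B_g^2+\tfrac12\Lambda^2D(g)\qquad\text{for every }0<r<1 .$$
This forces $D(g)=0$.

Finally, $\Delta(g)=\{c(g)+uR(g):\|u\|_\infty\le1\}$ is weakly compact in $L^1$, by weak\* compactness of the unit ball of $L^\infty$. Its image in $\mathcal S_*$ is therefore closed, and so contains $L$. ∎

**Corollary 2.9.** *Suppose that $H$ norms $\mathcal S$. For $L\in\mathcal S_*$ and $\epsilon>0$ there are $f\in H$ and $u\in\mathcal M$ such that $\|f\|^2<\|L\|_{\mathcal S}+\epsilon$, $\|u\|\le1$, and*
$$L(a)=\int a\,u\,|f|^2\,d\mu,\qquad a\in\mathcal S .$$

*Proof.* Take $c(g)=0$ and $R(g)=|g|^2$. These maps are continuous. If $|k|\le|g|^2$, then
$$|k|-|g+v|^2\le-2\operatorname{Re}[v,g]-|v|^2 .$$
So the field is expanding, with $Q(v)=|v|^2$ and $\eta=-2g$. Theorem 2.4 applies. ∎

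## 3. Moving a given vector

Factorization alone does not imply reflexivity, as the algebra generated by a nilpotent $2\times2$ Jordan block shows. We will also need to correct an approximate factorization by a small change of the vector. The difficulty is that the new vector may vanish where the old one did not. We deal with this by a different choice of discs.

In this section $K=L^2(\mu)$, and the quotient $0/0$ is read as $0$.

**Theorem 3.1.** *There is an absolute constant $C$ with the following property. Suppose that $H\subseteq L^2(\mu)$ norms $\mathcal S$. Let $f_0\in H$ and $k_0\in L^1$ satisfy $|k_0|\le|f_0|^2$, and let $L\in\mathcal S_*$ satisfy $\|L-k_0\|_{\mathcal S}<\epsilon$. Then there are $g\in H$ with $\|g\|^2<\epsilon$ and $k\in L^1$ representing $L$, such that*
$$|k|\le C|f_0+g|^2,\qquad|k-k_0|\le C|g|^2,\qquad\Big|\frac{k}{f_0+g}-\frac{k_0}{f_0}\Big|\le C|g| .\tag{3.2}$$

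*Proof.* Fix two smooth functions on $\mathbb R$:

- $\chi$ takes values in $[0,1]$, equals $0$ on $(-\infty,\frac13]$ and equals $1$ on $[\frac23,\infty)$;
- $\beta\ge0$ is supported in $[\frac14,\frac34]$, has a positive minimum $\beta_0$ on $[\frac13,\frac23]$, and satisfies $|\beta|,|\beta'|,|\beta''|\le\frac12$.

Put
$$A=\max\big(1,\ \|\chi''\|_\infty,\ \|\chi'\|_\infty^2/\beta_0\big),\qquad\Lambda=4A .$$

Write $f_0=\omega\rho$, where $\rho=|f_0|$ and $|\omega|=1$. For $g\in H$, define real functions $x,y$ by $f_0+g=\omega(x+iy)$, and set
$$c(g)=k_0\,\chi(x/\rho),\qquad R(g)=\Lambda\big(y^2+\rho^2\beta(x/\rho)\big).$$
Here and below, terms involving $x/\rho$ are taken to be $0$ where $\rho=0$. Then $c(0)=k_0$. Both maps are continuous into $L^1$, because $\chi$ and $\beta$ are Lipschitz and $|k_0|\le\rho^2$.

We show that this field is expanding. Fix $g\in H$ and $k\in\Delta(g)$. Abbreviate $R=R(g)$, and write $k=c(g)+\theta R$ with $|\theta|\le1$. For $v\in H$, write $v=\omega(t+iu)$ with $t,u$ real, and put $e=c(g+v)-c(g)$. Taylor's formula gives
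$$|e|\le\|\chi'\|_\infty\,\rho|t|,\qquad\Big|e-\frac{k_0}{\rho}\chi'(x/\rho)\,t\Big|\le\tfrac12At^2 .$$

On the set where $\rho>0$ and $x/\rho\in[\frac13,\frac23]$, we have $R\ge\beta_0\rho^2$. There
$$|\theta R-e|\le\big(R^2-2R\operatorname{Re}(\bar\theta e)+|e|^2\big)^{1/2}\le R-\operatorname{Re}(\bar\theta e)+\frac{|e|^2}{2R},$$
and the last term is at most $\frac12At^2$. Off that set the linear term of $e$ vanishes, so $|\theta R-e|\le R+\frac12At^2$. In both cases,
$$|k-c(g+v)|\le R+bt+At^2,\tag{3.3}$$
where $b=-\operatorname{Re}(\bar\theta k_0)\chi'(x/\rho)/\rho$. This function does not depend on $v$, and $|b|\le\|\chi'\|_\infty\,\rho$.

Taylor's formula also gives
$$R(g+v)\ge R+\Lambda\big(2yu+u^2+\rho\beta'(x/\rho)\,t-\tfrac14t^2\big).\tag{3.4}$$
Subtract (3.4) from (3.3) and recall that $A=\Lambda/4$. We obtain (2.3) with
$$\eta=\omega\big(b-\Lambda\rho\beta'(x/\rho)-2i\Lambda y\big),\qquad Q(v)=\Lambda\big(u^2-\tfrac12t^2\big).$$
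The norm of $\eta$ is bounded independently of $k$. Moreover $|Q(v)|\le\Lambda|v|^2$ and $Q(v)+Q(iv)=\frac12\Lambda|v|^2\ge2|v|^2$. So the field is expanding.

Theorem 2.4 now provides $g$ with $\|g\|^2<\epsilon$ and $k\in\Delta(g)$ representing $L$. Put $f=f_0+g$. We have $|y|\le\min(|f|,|g|)$, and $\rho\le4\min(|f|,|g|)$ wherever $\beta(x/\rho)\ne0$. Hence
$$R(g)\le9\Lambda\min(|f|^2,|g|^2).$$
Where $c(g)\ne0$ we have $\rho\le3|f|$, so $|c(g)|\le9|f|^2$. Where $c(g)\ne k_0$ we have $\rho\le3|g|$, so $|c(g)-k_0|\le9|g|^2$. This proves the first two inequalities of (3.2), with the constant $C_1=9\Lambda+9$.

For the third, consider first the set where $|f_0|>2|g|$. There $|f|\ge|f_0|/2\ge|g|$, and
$$\Big|\frac kf-\frac{k_0}{f_0}\Big|\le\frac{|k-k_0|}{|f|}+\frac{|k_0||g|}{|f||f_0|}\le(C_1+2)|g| .$$
Where $|f_0|\le2|g|$, the left side is at most $C_1|f|+|f_0|\le(3C_1+2)|g|$. So we may take $C=3C_1+2$. ∎

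# Part II: Operator theory

## 4. The cyclic case

In this section $\nu$ is a finite measure and $(L^\infty(\nu),H)$ is a subnormal pair acting on $L^2(\nu)$. We assume that $H$ is the $L^2(\nu)$-closure of its multiplier algebra $\mathcal A$. In particular $1\in H$. By Proposition 1.3, $H$ norms $\mathcal A$.

**Theorem 4.1.** *Let $T\in\mathcal B(H)$ satisfy $Tf\in\overline{\mathcal Af}$ for every $f\in H$. Then $T$ is multiplication by the function $\psi=T1$, and $\|\psi\|_\infty\le\|T\|$.*

For $a\in\mathcal A$ put
$$v_a=Ta-a\psi\in H .$$
We have to show that $v_a=0$. If $H$ were a space of analytic functions, we could argue that $T(a-\lambda)$ vanishes wherever $a-\lambda$ does. Here there need not be any bounded point evaluations, and the next lemma takes the place of that argument.

**Lemma 4.2.** *Let $a\in\mathcal A$, and let $h\in L^2(\nu)$ be orthogonal to $H$. Then for almost every $\lambda\in\mathbb C$, with respect to area measure $m$,*
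$$\int\frac{v_a\bar h}{a-\lambda}\,d\nu=0 .$$

*Proof.* For $N=1,2,\dots$ put
$$E_N(\lambda)=\{|h|\le N|a-\lambda|^2\},\qquad\epsilon_N(\lambda)=\int_{E_N(\lambda)^c}|h|\,d\nu .$$
A given point lies outside $E_N(\lambda)$ exactly when $\lambda$ lies in a disc of area $\pi|h|/N$. Hence
$$\int_{\mathbb C}N\epsilon_N(\lambda)\,dm(\lambda)=\pi\|h\|_2^2 .$$
By Fatou's lemma, $\liminf_N N\epsilon_N(\lambda)<\infty$ for almost every $\lambda$. For almost every $\lambda$ it is also true that $\nu\{a=\lambda\}=0$ and, by Fubini's theorem, that $v_a\bar h/(a-\lambda)$ is integrable.

Fix $\lambda$ with these three properties. Choose $B$ so that $N\epsilon_N(\lambda)<B$ for infinitely many $N$, and from now on let $N\to\infty$ through these values. Write $E_N=E_N(\lambda)$, and put
$$F=a-\lambda\in H,\qquad k^0_N=N^{-1}1_{E_N}\bar h .$$
Then $|k_N^0|\le|F|^2$. Since $\bar h$ annihilates $\mathcal A$,
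$$\|k^0_N\|_{\mathcal A}=N^{-1}\|1_{E_N^c}\bar h\|_{\mathcal A}<B/N^2 .$$
Apply Theorem 3.1 to $F$ and $k_N^0$, with $L=0$. It gives $g_N\in H$ with $\|g_N\|_2<\sqrt B/N$ and a function $k_N$ annihilating $\mathcal A$, which together satisfy (3.2). Define
$$p_N=\frac{Nk_N^0}{F},\qquad q_N=\frac{Nk_N}{F+g_N}.$$

By (3.2), $\|q_N-p_N\|_2\le C\sqrt B$. By the definition of $E_N$,
$$\|p_N\|_2^2=\int_{E_N}\frac{|h|^2}{|F|^2}\,d\nu\le N\|h\|_1 .$$
Therefore
$$\|g_N\|_2\,\|q_N\|_2=O(N^{-1/2}).\tag{4.3}$$
Next,
$$F(q_N-p_N)=N(k_N-k_N^0)-g_Nq_N .$$
The right side tends to $0$ in $L^1(\nu)$, by (3.2) and (4.3). The sequence $q_N-p_N$ is bounded in $L^2(\nu)$, and $F\cdot L^\infty(\nu)$ is dense in $L^2(\nu)$. It follows that
$$q_N-p_N\to0\quad\text{weakly in }L^2(\nu).\tag{4.4}$$

We now use the hypothesis on $T$. For $b\in\mathcal A$,
$$\int b\,(F+g_N)\,q_N\,d\nu=N\int b\,k_N\,d\nu=0 .$$
Since $T(F+g_N)$ lies in the closure of $\mathcal A(F+g_N)$, we get $\int T(F+g_N)\,q_N\,d\nu=0$. Thus
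$$\int(TF)\,p_N\,d\nu=-\int(TF)(q_N-p_N)\,d\nu-\int(Tg_N)\,q_N\,d\nu ,$$
and this tends to $0$ by (4.3) and (4.4).

But $TF=v_a+F\psi$, so the left side equals
$$\int_{E_N}\Big(\frac{v_a}{a-\lambda}+\psi\Big)\bar h\,d\nu .$$
The sets $E_N$ increase to a set of full measure, and $\int\psi\bar h\,d\nu=0$ because $\psi\in H$. Dominated convergence completes the proof. ∎

*Proof of Theorem 4.1.* We use the elementary formula
$$\int_{|\lambda|<r}\frac{dm(\lambda)}{z-\lambda}=\pi\bar z,\qquad|z|<r .$$
Take $r>\|a\|_\infty$ and integrate the identity of Lemma 4.2 over $|\lambda|<r$. By Fubini's theorem,
$$\int\bar a\,v_a\bar h\,d\nu=0,\qquad a\in\mathcal A,\quad h\perp H .$$
The form $(a,b)\mapsto\int\bar b\,v_a\bar h\,d\nu$ on $\mathcal A$ is sesquilinear and vanishes on the diagonal, so it vanishes identically. Hence $\bar bv_a\in H$ for all $a,b\in\mathcal A$. Since $H$ is invariant under $\mathcal A$ and weakly closed, (1.2) gives
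$$L^\infty(\nu)\,v_a\subseteq H .$$

Fix $a$ and let $E=\{v_a\ne0\}$. Then $H$ contains $1_EL^2(\nu)$, so $1_G\in\mathcal A$ for every measurable $G\subseteq E$. The subspaces $1_GH$ and $(1-1_G)H$ are invariant under $\mathcal A$, and hence under $T$. Thus $T$ commutes with each such $1_G$. By uniform approximation it commutes with multiplication by $1_Ea$ as well. Therefore
$$v_a=1_Ev_a=T(1_Ea)-1_Ea\,T1=0 .$$

We have shown that $Ta=\psi a$ for all $a\in\mathcal A$. Since $\mathcal A$ is dense in $H$, passing to almost everywhere convergent subsequences gives $Tf=\psi f$ for all $f\in H$. In particular $\|\psi^n\|_2=\|T^n1\|_2\le\|T\|^n\|1\|_2$ for every $n$, and so $\|\psi\|_\infty\le\|T\|$. ∎

## 5. Factorization and reflexivity

Now let $(\mathcal M,H)$ be an arbitrary subnormal pair, with multiplier algebra $\mathcal A$.

**Theorem 5.1.** *Let $\mathcal S$ be a weak\* closed subspace of $\mathcal A$. For $L\in\mathcal S_*$ and $\epsilon>0$ there are $f,h\in H$ such that*
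$$L(a)=\langle af,h\rangle\quad(a\in\mathcal S),\qquad\|h\|^2\le\|f\|^2<\|L\|_{\mathcal S}+\epsilon .$$

*Proof.* By Proposition 1.3, $H$ norms $\mathcal S$. Take $f$ and $u$ from Corollary 2.9, and put $h=P_Hu^*f$. Since $af\in H$, we have $L(a)=\langle af,u^*f\rangle=\langle af,h\rangle$. ∎

**Corollary 5.2.** *For every weak\* closed subspace $\mathcal S\subseteq\mathcal A$ and every $a\in\mathcal A$,*
$$\operatorname{dist}(a,\mathcal S)=\sup\{\operatorname{dist}(af,\mathcal Sf):f\in H,\ \|f\|\le1\}.$$

*Proof.* The right side is clearly at most the left. By duality, the left side is the supremum of $|L(a)|$ over the functionals $L\in\mathcal A_*$ of norm less than $1$ that vanish on $\mathcal S$. By Theorem 5.1, such a functional has the form $\langle\,\cdot\,f,h\rangle$ on $\mathcal A$, with $\|f\|,\|h\|\le1$. Then $h\perp\mathcal Sf$, so $|L(a)|\le\operatorname{dist}(af,\mathcal Sf)$. ∎

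**Theorem 5.3.** *Every weak\* closed linear subspace of $\phi(\mathcal A)$ is reflexive.*

*Proof.* By Proposition 1.3, such a subspace has the form $\phi(\mathcal S)$ with $\mathcal S\subseteq\mathcal A$ weak\* closed. Let $T\in\mathcal B(H)$ satisfy $Tf\in\overline{\mathcal Sf}$ for every $f\in H$. Then $T$ leaves every $\mathcal A$-invariant subspace of $H$ invariant. We may assume that $\|T\|\le1$.

Fix a nonzero $f\in H$ and let $\nu=|f|^2\mu$. The map $bf\mapsto b$ identifies $\overline{\mathcal Mf}$ with $L^2(\nu)$. It carries $\overline{\mathcal Af}$ to a subspace $H_f$, whose multiplier algebra $\mathcal A_f\subseteq L^\infty(\nu)$ contains the image of $\mathcal A$. Hence $\mathcal A_f$ generates $L^\infty(\nu)$ and is dense in $H_f$. Moreover, the restriction of $T$ satisfies $Tg\in\overline{\mathcal A_fg}$ for all $g\in H_f$. Theorem 4.1 therefore gives $\psi_f\in\mathcal M$ with
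$$Tf=\psi_ff,\qquad\|\psi_f\|\le1 .\tag{5.4}$$

We next assemble the $\psi_f$ into a single operator. Let $b_1,\dots,b_n\in\mathcal M$ be simple functions, and let $\xi_1,\dots,\xi_n\in H$. Write $b_i=\sum_jb_{ij}p_j$, with scalars $b_{ij}$ and mutually orthogonal projections $p_j\in\mathcal M$, and put $f_j=\sum_ib_{ij}\xi_i$. By (5.4),
$$\sum_ib_iT\xi_i=\sum_jp_jTf_j=\Big(\sum_jp_j\psi_{f_j}\Big)\sum_ib_i\xi_i .\tag{5.5}$$
The operator in parentheses is a contraction in $\mathcal M$. So the rule $\sum b_i\xi_i\mapsto\sum b_iT\xi_i$ is well defined and linear on a dense subspace of $K$. It extends to a contraction $\tilde T$ on $K$, with $\tilde T|_H=T$.

Consider the set of $\xi\in K$ such that $\tilde T\xi=b\xi$ for some contraction $b\in\mathcal M$. It is dense by (5.5). It is closed because the unit ball of $\mathcal M$ is compact in the weak operator topology. So it is all of $K$.

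It follows that $\tilde T$ leaves invariant the range and the kernel of every projection in $\mathcal M'$. Hence $\tilde T\in\mathcal M''=\mathcal M$. Since $\tilde TH\subseteq H$, we have $\tilde T\in\mathcal A$. Corollary 5.2 now shows that $\operatorname{dist}(\tilde T,\mathcal S)=0$, and so $T\in\phi(\mathcal S)$. ∎

*Proof of the Theorem in the Introduction.* Let $(\mathcal M,H)$ be the pair associated with $\mathcal G$. By Proposition 1.3, $\phi(\mathcal A)$ is a weak\* closed unital algebra containing $\mathcal G$. Hence $\mathcal W(\mathcal G)=\phi(\mathcal S)$ for a weak\* closed subalgebra $\mathcal S\subseteq\mathcal A$, and $\phi$ identifies the weak\* continuous functionals on the two algebras isometrically. Assertion (1) is Theorem 5.1, and assertion (2) is Theorem 5.3. ∎

## 6. Applications

We first record the result for tuples.

**Corollary 6.1.** *Let $(T_1,\dots,T_d)$ be a subnormal $d$-tuple. An operator that leaves invariant all of its common invariant subspaces is a weak\* limit of polynomials in $T_1,\dots,T_d$. The weak\* and weak operator closures of the polynomials coincide, and the two topologies agree on this algebra.*

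*Proof.* The first statement is assertion (2) of the Theorem. A reflexive algebra is closed in the weak operator topology, so the two closures coincide. The topologies agree by assertion (1). ∎

Since the family $\mathcal G$ is arbitrary, we also obtain information about algebras attached to a single operator that are larger than the one generated by the polynomials.

**Corollary 6.2.** *Let $S$ be a subnormal operator, and let $X\subseteq\mathbb C$ be any compact set containing its spectrum. Then the weak\* closure of*
$$\{r(S): r\text{ rational with poles off }X\}$$
*is reflexive and has property $(\mathbb A_1(1))$.*

*Proof.* The minimal normal extension $N$ of $S$ satisfies $\sigma(N)\subseteq\sigma(S)$; see [8]. So the commuting normal operators $r(N)$ extend the operators $r(S)$, and the Theorem applies. ∎

**Corollary 6.3.** *If $\mathcal G$ is subnormal and $\mathcal W(\mathcal G)$ has a cyclic vector, then the commutant of $\mathcal G$ is reflexive.*

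*Proof.* As in the proof of Theorem 5.3, we may take $K=L^2(\nu)$ with cyclic vector $1$. An operator $T$ in the commutant satisfies $Tb=b\,T1$ for every $b\in\mathcal A$ with $\phi(b)\in\mathcal W(\mathcal G)$, and these functions are dense in $H$. The last paragraph of the proof of Theorem 4.1 shows that $T\in\phi(\mathcal A)$. Since $\phi(\mathcal A)$ is commutative, it equals the commutant. Now apply Theorem 5.3. ∎

*Remarks.* By a theorem of Athavale [3], commuting operators with $\sum T_j^*T_j=\mathbf 1$ form a subnormal tuple. This is also the case of defect zero in Arveson's model theorem [2, Theorem 8.5 and its Corollary 1]. Thus Corollary 6.1 contains Didas's theorem [11].

Property $(\mathbb A_1(1))$ is the hypothesis under which Davidson and Hamilton [10] obtain Nevanlinna–Pick theorems for algebras of multipliers. Theorem 5.1 verifies it whenever the multiplication operators form a subnormal family.

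Corollary 5.2 gives the distance to $\mathcal S$ only for elements of $\mathcal A$. We do not know whether a comparable estimate holds for all operators on $H$, that is, whether these algebras are hyperreflexive.

## Appendix. A variational principle

The following is a form of the Borwein–Preiss principle [7]. We include the short proof.

**Lemma A.1.** *Let $\Theta:H\to[0,\infty)$ be continuous, and let $\tau>0$. There is $g\in H$ such that $\Theta(g)\le\Theta(0)$ and*
$$\tfrac12\big(\Theta(g+v)+\Theta(g-v)\big)\ge\Theta(g)-\tau\|v\|^2,\qquad v\in H .$$

*Proof.* Put $x_0=0$ and $\Theta_0=\Theta$. Given $x_n$ and $\Theta_n$, define
$$\Theta_{n+1}(x)=\Theta_n(x)+\tau2^{-n-1}\|x-x_n\|^2 .$$
Since $\Theta_{n+1}(x_n)=\Theta_n(x_n)$, we can choose $x_{n+1}$ so that
$$\Theta_{n+1}(x_{n+1})\le\min\big(\Theta_n(x_n),\ \inf\Theta_{n+1}+8^{-n-1}\big).$$
For $n\ge1$,
$$\tau2^{-n-1}\|x_{n+1}-x_n\|^2=\Theta_{n+1}(x_{n+1})-\Theta_n(x_{n+1})\le\Theta_n(x_n)-\inf\Theta_n\le8^{-n}.$$
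Hence $x_n$ converges to some $g\in H$. From $\Theta(x_n)\le\Theta_n(x_n)\le\Theta(0)$ we get $\Theta(g)\le\Theta(0)$.

The functions $\Theta_n$ increase to
$$\Theta_\infty(x)=\Theta(x)+\tau\sum_{n\ge0}2^{-n-1}\|x-x_n\|^2<\infty .$$
For $1\le j\le n$,
$$\Theta_j(x_n)\le\Theta_n(x_n)\le\inf\Theta_\infty+8^{-n}.$$
Letting $n\to\infty$ and then $j\to\infty$, we see that $g$ minimizes $\Theta_\infty$. Average the two inequalities $\Theta_\infty(g\pm v)\ge\Theta_\infty(g)$ and apply the parallelogram law. ∎
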